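\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\dimH}{dim_H}

\begin{document}
\title{Dimension Drop for Bernoulli Convolutions beyond Pisot and Salem Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We show that for every biased coin there are infinitely many
$\beta$, neither Pisot nor Salem, for which the Bernoulli convolution
has similarity dimension greater than one and Hausdorff dimension less
than one. These parameters have unbounded Mahler measure and form a
set of positive box dimension. We also give an explicit infinite
family of such parameters for the uniform distribution on $m$ digits,
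for each $m\geq3$. The case of the fair coin is left open.
\end{abstract}

\section{Introduction}

Let $\beta\in(1,2)$ and $p\in(0,1)$, and put $q=1-p$. The Bernoulli
convolution $\nu_{\beta,p}$ is the law of $\sum_{i\geq1}a_i\beta^{-i}$,
where the digits $a_i$ are independent and equal to $0$ and $1$ with
probabilities $p$ and $q$. Write
\[
h(p)=-p\log p-q\log q,\qquad \beta_p=e^{h(p)}.
\]
The similarity dimension is $h(p)/\log\beta$, so $\nu_{\beta,p}$ has
dimension less than one when $\beta>\beta_p$. We call $\beta$
\emph{exceptional for $p$} if $\beta<\beta_p$ and nevertheless
$\dimH\nu_{\beta,p}<1$. The central problem in the dimension theory of
these measures is to describe the exceptional parameters.

The classical examples are the Pisot numbers, by the work of
Erd\H{o}s \cite{Erdos} and Garsia \cite{Garsia}. In the other
direction, $\nu_{\beta,p}$ is absolutely continuous for almost every
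$\beta<\beta_p$ \cite{Solomyak,ShmerkinSolomyak}. Hochman
\cite{Hochman} showed that the exceptional parameters have packing
dimension zero, and Varj\'u \cite{Varju} showed for $p=1/2$ that they
are all algebraic. The recent proofs of the exact overlaps conjecture
\cite{OpenAI148,KittleKogler} imply, for every $p$, that they are
roots of polynomials with coefficients in $\{-1,0,1\}$.

It remains to decide which of these roots occur. Breuillard and
Varj\'u \cite{BV} ruled out those whose Mahler measure is large
enough, as long as $\beta$ stays away from $\beta_p$. Akiyama, Feng,
Kempton and Persson \cite{AFKP} gave an algorithm which approximates
the dimension for any algebraic $\beta$. They applied it with $p=1/2$
to hyperbolic numbers of low degree, that is, to numbers with no
conjugate of modulus one. Every non-Pisot example that they could
compute has dimension one, and they raised the possibility that only
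Pisot numbers are exceptional.

For $p=1/2$ this is now known to be false. It was shown in
\cite{OpenAI153} that the measure is singular for the two quartic
Salem numbers in $(1,2)$ and for one non-Pisot number of degree $31$.
Cheng, Fang, Ma and Zhang \cite{CFMZ} proved that the dimension is
less than one for the two Salem numbers. These results leave open
whether, for a given coin, the non-Pisot exceptions are a few
accidents or an infinite family.

We answer this question for every $p\neq1/2$, and for the uniform
distribution on three or more digits. We do not answer it for
$p=1/2$. The obstacle is described in Section~\ref{sec:comments}.

The underlying mechanism is known. An exact overlap lowers the entropy,
and this forces a dimension drop if the similarity dimension is close
enough to one. It was used for two maps with different contraction
ratios by Ngai and Wang \cite{NgaiWang} and Neunh\"auserer
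\cite{Neunhauserer}. It shows at once that any root in $(1,2)$ of a
$\{-1,0,1\}$-polynomial is exceptional for \emph{some} $p$. With $p$
fixed, however, we have to find overlaps whose probability is larger
than the distance from their parameter to $\beta_p$. We know of no
earlier infinite family of non-Pisot exceptions for a fixed coin.

\subsection{Statement of Results}

Let $M(\beta)$ denote the Mahler measure of $\beta$. Pisot and Salem
numbers satisfy $M(\beta)=\beta$. For $M\geq2$, let $E(p,M)$ be the
set of hyperbolic algebraic integers $\beta$ which are exceptional for
$p$ and have $M(\beta)>M$. This set contains no Pisot or Salem
numbers. Our main result says that it becomes dense as one approaches
$\beta_p$.

\begin{theorem}\label{thm1}
  There is an absolute constant $\kappa<1$ with the following
  property. Let $p\neq1/2$, $M\geq2$ and $n\geq1$. For all
  sufficiently small $r>0$, every open interval of length $r$
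  contained in $(\beta_p-r^\kappa,\beta_p)$ contains infinitely many
  points of $E(p,M)$, and a point of the $n$th derived set of
  $E(p,M)$.
\end{theorem}

There are $\lfloor r^{\kappa-1}\rfloor$ disjoint intervals of this
kind, which gives the following.

\begin{cor}\label{cor1}
  Let $p\neq1/2$. The parameters which are exceptional for $p$ and are
  neither Pisot nor Salem form a set of lower box dimension at least
  $1-\kappa$. The Mahler measure is unbounded on this set, and its
  derived sets of all finite orders are non-empty.
\end{cor}

Thus ``packing dimension'' cannot be replaced by ``box dimension'' in
Hochman's theorem, and no lower bound on $M(\beta)$ guarantees
dimension one on the whole of $(1,\beta_p)$. By contrast, the second
derived set of the Pisot numbers does not meet $(1,2)$
\cite{GrandetHugot}.

Our second result shows that bias is not essential. Let
$\mu_{\beta,m}$ be the law of $\sum_{i\geq1}a_i\beta^{-i}$ when the
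$a_i$ are independent and uniform on $\{0,\ldots,m-1\}$. Its
similarity dimension exceeds one exactly when $\beta<m$.

\begin{theorem}\label{thm2}
  Let $m\geq3$, and let $\beta_N$ be the positive root of
  \[
  x^{N+3}=(m-1)(x^{N+2}+x^{N+1}+\cdots+x^3)+1.
  \]
  For all sufficiently large $N$, the number $\beta_N$ lies in
  $(1,m)$, is hyperbolic and is not Pisot, and
  $\dimH\mu_{\beta_N,m}<1$.
\end{theorem}

In particular, all of the measures in these theorems are singular. For
$m=2$, the polynomials of Theorem~\ref{thm2} are among those used by
Feng and Wang \cite{FengWang} to construct non-Pisot Bernoulli
convolutions without a density in $L^2$.

\section{Preliminary Results}

In this section we bound the entropy lost through an exact overlap,
and we describe the roots of polynomials with one long gap. We write
$\lambda=1/\beta$ throughout.

Let $a_0,a_1,\ldots$ be independent digits with a common law on
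$\{0,\ldots,m-1\}$, of Shannon entropy $h$, and put
$S_n=\sum_{i=0}^na_i\lambda^i$. The Garsia entropy is
$H(\beta)=\lim_{n\to\infty}H(S_n)/n$. We denote it by $H(\beta,p)$ for
the coin of bias $p$. The corresponding self-similar measure $\nu$
satisfies
\begin{equation}\label{eq:dim}
  \dimH\nu=\min\Bigl\{1,\frac{H(\beta)}{\log\beta}\Bigr\},
\end{equation}
see \cite{Hochman,BV,OpenAI148,KittleKogler}. We only need the easy
inequality $\leq$.

The first step in the next proof is the standard formula for entropy
increments of a random walk, as in \cite{KV}. For a word
$u=u_0\cdots u_n$, let $\mathbb P(u)$ be its probability.

\begin{lemma}\label{lem:loss}
  Let $\mathcal M$ be a collection of disjoint pairs $\{u,v\}$ of
  words of length $n+1$, each satisfying $u_0\neq v_0$ and
  $\sum u_i\lambda^i=\sum v_i\lambda^i$. Then
  \begin{align*}
    h-H(\beta)&\geq\sum_{\{u,v\}\in\mathcal M}
    \bigl(\mathbb P(u)+\mathbb P(v)\bigr)\,
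    h\Bigl(\frac{\mathbb P(u)}{\mathbb P(u)+\mathbb P(v)}\Bigr)\\
    &\geq2\log2\sum_{\{u,v\}\in\mathcal M}
    \min\{\mathbb P(u),\mathbb P(v)\}.
  \end{align*}
\end{lemma}

\begin{proof}
  The pair $(a_0,S_k)$ carries the same information as the independent
  pair $(a_0,S_k-a_0)$, whose entropy is $h+H(S_{k-1})$. Hence
  \[
  H(S_k)-H(S_{k-1})=h-H(a_0\mid S_k).
  \]
  For $k\geq n$, the difference $S_k-S_n$ is independent of
  $(a_0,S_n)$, so $H(a_0\mid S_k)\geq H(a_0\mid S_n)$. Averaging over
  $k$ gives $h-H(\beta)\geq H(a_0\mid S_n)$.

  Partition the words of length $n+1$ into the pairs of $\mathcal M$
  and singletons. Since $S_n$ is constant on each cell,
  $H(a_0\mid S_n)$ is at least the conditional entropy of $a_0$ given
  this partition. That is the first sum in the statement. The second
  inequality follows from $h(t)\geq2\log2\cdot\min\{t,1-t\}$.
\end{proof}

Let $\mathcal P$ be the set of polynomials with coefficients in
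$\{-1,0,1\}$ and constant term $1$. If $A\in\mathcal P$ has $a$
coefficients equal to $1$ and $b$ equal to $-1$, we define its
\emph{weight} by
\[
W(A)=\min\{p^aq^b,\ p^bq^a\}.
\]
The weight does not depend on the positions of the coefficients.
Adding one term multiplies it by at least $\min\{p,q\}$.

\begin{cor}\label{cor:weight}
  If $A\in\mathcal P$ and $A(\lambda)=0$, then
  $H(\beta,p)\leq h(p)-W(A)$.
\end{cor}

\begin{proof}
  Pair two binary words $u,v$ when $u-v$ is the coefficient vector of
  $A$. This determines $u$ and $v$ on the support of $A$, and
  elsewhere they agree. The pairs are disjoint, and the sum of
  $\min\{\mathbb P(u),\mathbb P(v)\}$ over them is $W(A)$. Now apply
  Lemma~\ref{lem:loss}, noting that $2\log2>1$.
\end{proof}

To control Galois conjugates we use two known results. A polynomial
$F$ is \emph{reciprocal} if $F(z)=\pm z^{\deg F}F(1/z)$. The
\emph{non-reciprocal part} of an integer polynomial is what remains
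after its irreducible reciprocal factors are removed. All integrals
below are over the unit circle, with respect to normalised Lebesgue
measure. Let $A,B\in\mathbb Z[z]$ be coprime, with $A(0)B(0)\neq0$.

\begin{enumerate}
\item[(S)] (Schinzel \cite{Schinzel}, Filaseta, Ford and Konyagin
  \cite{FFK}.) For all sufficiently large $k$, the non-reciprocal part
  of $A+z^kB$ is irreducible or $\pm1$, apart from two possible
  exceptions. These are that $-AB$ is an $\ell$th power for a prime
  $\ell$ dividing $k$, or that $4$ divides $k$ and, for a common
  choice of sign, one of $\pm A,\pm B$ is a fourth power and the other
  is four times a fourth power.
\item[(B)] (Boyd \cite{Boyd}, combined with Jensen's formula.) As
  $k\to\infty$,
  \[
  \int\log|A+z^kB|\longrightarrow\int\log\max\{|A|,|B|\}.
  \]
\end{enumerate}

\begin{lemma}\label{lem:gap}
  Let $A,B$ be as above. Suppose that $A(0)=1$, that $A$ has a simple
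  root $\lambda\in(0,1)$, and that $|A|$ and $|B|$ are not identically
  equal on the unit circle. For large $k$, the polynomial $A+z^kB$ has
  a real root $\lambda_k\neq\lambda$, with $\lambda_k\to\lambda$, such
  that $1/\lambda_k$ is a hyperbolic algebraic integer. Moreover,
  \[
  \log M(1/\lambda_k)=\int\log|A+z^kB|
  \longrightarrow\int\log\max\{|A|,|B|\}.
  \]
\end{lemma}

\begin{proof}
  The root exists because $A$ changes sign at $\lambda$ and $z^kB\to0$
  uniformly near $\lambda$. It differs from $\lambda$ because
  $B(\lambda)\neq0$. Its inverse is an algebraic integer because
  $A(0)=1$.

  Let $\zeta$ be a root of a reciprocal factor of $A+z^kB$. Then
  $1/\zeta$ is also a root, so
  $A(\zeta)A(1/\zeta)=B(\zeta)B(1/\zeta)$. By assumption this confines
  $\zeta$ to a finite set which does not depend on $k$. As $A$ and $B$
  are coprime, a member of this set which is not a root of unity can
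  be a root of $A+z^kB$ for at most one $k$. So for large $k$ all
  irreducible reciprocal factors are cyclotomic.

  Since $AB$ has a simple root, neither exception in (S) occurs. Thus
  $A+z^kB$ is a product of cyclotomic polynomials and one irreducible
  non-reciprocal polynomial, which must vanish at $\lambda_k$. An
  irreducible integer polynomial with a root of modulus one is
  reciprocal, so $1/\lambda_k$ is hyperbolic. Cyclotomic factors have
  Mahler measure one, and the last assertion follows from (B).
\end{proof}

\section{Likely Overlaps and Upper Bounds for Garsia Entropy}

Replacing $p$ by $q$ reflects $\nu_{\beta,p}$, so we assume that
$p<1/2$. We shall construct polynomials with a root in a prescribed
interval of length $r$ and with weight at least a constant times
$r^{\kappa_0}$, where $\kappa_0<1$. Since $r^{\kappa_0}$ is much
larger than $r$, there is then room to add further terms, and we use
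these to control the conjugates.

\subsection{Polynomials of Large Weight}

The construction depends on the two functions
\[
\sigma(\beta)=\frac{(\beta-1)^2}{4\beta},\qquad
g(\beta)=\beta-2+\frac1{\beta+1}.
\]

\begin{lemma}\label{lem:numbers}
  There is an absolute constant $\kappa_0\in(0,1)$ such that, for all
  $p\in(0,1/2]$,
  \[
  \sigma(\beta_p)^{\kappa_0}<pq\qquad\text{and}\qquad
  g(\beta_p)<p^{1/\kappa_0}.
  \]
\end{lemma}

\begin{proof}
  We first prove the inequalities with $1$ in place of $\kappa_0$. By
  Jensen's inequality, $h(p)\leq2\log(\sqrt p+\sqrt q)$, that is,
  $\beta_p\leq1+2\sqrt{pq}$. Hence
  $\sigma(\beta_p)\leq pq/\beta_p<pq$.

  Put $t=1-2p$. Then $2-\beta_p\geq1-\sqrt{1-t^2}\geq t^2/2$. Since
  $g(2)=1/3$ and $g'\geq3/4$ on $[1,2]$,
  \[
  g(\beta_p)\leq\frac13-\frac{3t^2}8
  =p-\frac38\Bigl(t-\frac23\Bigr)^2\leq p.
  \]
  The first inequality is strict for $t>0$ and the last is strict for
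  $t=0$. So $g(\beta_p)<p$.

  As $p\to0$ we have $\beta_p-1=O(p\log(1/p))$ and
  $g(\beta_p)\to-1/2$. Hence there is $p_0>0$ such that any
  $\kappa_0\in[3/4,1)$ works for $p\leq p_0$. By compactness, any
  $\kappa_0$ close enough to $1$ works on $[p_0,1/2]$.
\end{proof}

\begin{prop}\label{prop:main}
  Let $0<p<1/2$. There are $c>0$, an open interval
  $U\subset(1/2,1)$ containing $1/\beta_p$, an integer $k$ and a
  polynomial $A_0\in\mathcal P$ of degree at most $k$ with the
  following properties. Let $\mathcal Q$ be the set of polynomials in
  $\mathcal P$ which agree with $A_0$ up to degree $k$.
  \begin{enumerate}
  \item Every $A\in\mathcal Q$ satisfies $A'\leq-1/2$ on $U$.
  \item For every $\lambda\in U$ and $\rho\in(0,1)$ there is
    $A\in\mathcal Q$ with
    \[
    |A(\lambda)|\leq\rho\qquad\text{and}\qquad
    W(A)\geq c\rho^{\kappa_0}.
    \]
  \end{enumerate}
\end{prop}

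We build $A$ one term at a time, with two choices at each step. Digit
by digit completion is also used to place roots in \cite{OpenAI153},
but without control of the number or the signs of the terms. Here the
weight is a minimum of two products, and both must be kept large. For
this we use a smoothed minimum, in the manner of Blackwell's
approachability theorem \cite{Blackwell}.

\begin{proof}
  \emph{The initial polynomial.} Put $\lambda_p=1/\beta_p\in(1/2,1)$,
  and let $1=\sum_{i\geq1}d_i\lambda_p^i$ be the greedy expansion of
  $1$. Then $d_i\in\{0,1\}$ and $d_1=1$. The remainder after $k$ digits
  lies in $[0,\lambda_p^k)$, and it is less than $\lambda_p^{k+1}$
  when $d_{k+1}=0$. Infinitely many digits are zero, since
  $\sum_{i>k}\lambda_p^i>\lambda_p^k$. Choose $k$ with $d_{k+1}=0$, so
  large that $\sum_{i>k}iz^{i-1}\leq1/2$ for
  $0\leq z\leq(1+\lambda_p)/2$, and put
  \[
  A_0(z)=1-\sum_{i=1}^kd_iz^i.
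  \]
  As $A_0'\leq-1$ on $[0,1]$, part 1 holds for any
  $U\subset(1/2,(1+\lambda_p)/2)$.

  For $\theta>0$ let
  \[
  \gamma=\Bigl(\frac{p^{-\theta}+q^{-\theta}}2\Bigr)^{-2/\theta}.
  \]
  This tends to $pq$ as $\theta\to0$. By Lemma~\ref{lem:numbers} and
  continuity, we can fix $\theta$ and $U$ so that, for all
  $\lambda=1/\beta\in U$,
  \begin{equation}\label{eq:U}
    |A_0(\lambda)|<\lambda^{k+1},\qquad
    \sigma(\beta)^{\kappa_0}<\gamma,\qquad
    g(\beta)<p^{1/\kappa_0}.
  \end{equation}

  \emph{The two moves.} Fix $\lambda\in U$. We construct polynomials
  $A_t\in\mathcal Q$ and integers $k=k_0<k_1<\cdots$ such that
  \begin{equation}\label{eq:inv}
    \deg A_t\leq k_t,\qquad y_t:=|A_t(\lambda)|\leq\lambda^{k_t+1}.
  \end{equation}
  We stop as soon as $y_t\leq\rho$, which must eventually happen. If
  $y_t>\rho$, let $e_t\in\{-1,1\}$ be the sign of $-A_t(\lambda)$, and
  define $j\geq k_t+1$ by $\lambda^{j+1}<y_t\leq\lambda^j$. There are
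  two possible moves.
  \begin{itemize}
  \item \emph{Overshoot:} $A_{t+1}=A_t+e_tz^j$ and $k_{t+1}=j$. Then
    $y_{t+1}=fy_t$, where $\lambda^j=(1+f)y_t$, and we set
    $e_{t+1}=-e_t$.
  \item \emph{Undershoot:} $A_{t+1}=A_t+e_tz^{j+1}$ and $k_{t+1}=j+1$.
    Then $y_{t+1}=f'y_t$, where $\lambda^{j+1}=(1-f')y_t$, and we set
    $e_{t+1}=e_t$.
  \end{itemize}
  In both cases $e_{t+1}$ is the sign of $-A_{t+1}(\lambda)$, unless
  this value is zero. We have $f+\beta f'=\beta-1$, and so by the
  inequality of arithmetic and geometric means,
  \begin{equation}\label{eq:prod}
    ff'\leq\sigma(\beta).
  \end{equation}

  An overshoot always preserves \eqref{eq:inv}, because
  $\lambda^j-\lambda^{j+1}<\lambda^{j+1}$. An undershoot preserves it
  exactly when $f'\leq\lambda(1-f')$, that is, when
  $f'\leq1/(\beta+1)$. In that case we say that it is \emph{allowed}.
  If it is not allowed, then
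  \begin{equation}\label{eq:forced}
    f<\beta-1-\frac{\beta}{\beta+1}=g(\beta)<p^{1/\kappa_0}.
  \end{equation}

  \emph{The choice of move.} Suppose that $a$ of the signs
  $e_1,\ldots,e_t$ are positive and $b$ are negative. Put
  \[
  u_t=p^aq^b,\qquad v_t=p^bq^a,\qquad
  \Phi_t=(u_t^{-\theta}+v_t^{-\theta})^{-1/\theta}\leq\min\{u_t,v_t\}.
  \]
  Let $\alpha=u_t^{-\theta}/(u_t^{-\theta}+v_t^{-\theta})$. According
  to whether $e_{t+1}$ is $1$ or $-1$, the ratio $\Phi_{t+1}/\Phi_t$
  equals $x_+$ or $x_-$, where
  \[
  x_+^{-\theta}=\alpha p^{-\theta}+(1-\alpha)q^{-\theta},\qquad
  x_-^{-\theta}=\alpha q^{-\theta}+(1-\alpha)p^{-\theta}.
  \]
  Both $x_+$ and $x_-$ are at least $p$. Also
  $x_+^{-\theta}+x_-^{-\theta}=p^{-\theta}+q^{-\theta}$, which gives
  $x_+x_-\geq\gamma$.

  We claim that some move preserving \eqref{eq:inv} satisfies
  \begin{equation}\label{eq:step}
    \frac{\Phi_{t+1}}{\Phi_t}\geq
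    \Bigl(\frac{y_{t+1}}{y_t}\Bigr)^{\kappa_0}.
  \end{equation}
  If the undershoot is not allowed, then the overshoot satisfies
  \eqref{eq:step} by \eqref{eq:forced}. Otherwise both moves are
  available, and they give opposite values of $e_{t+1}$. If
  \eqref{eq:step} failed for both, then multiplying the two
  inequalities would give $\gamma\leq x_+x_-<(ff')^{\kappa_0}$. This
  contradicts \eqref{eq:U} and \eqref{eq:prod}, and proves the claim.
  We always make a move satisfying \eqref{eq:step}.

  \emph{The weight.} Let $T$ be the stopping time and put $A=A_T$. If
  $T=0$ then $W(A)\geq p^{k+1}$. Otherwise $A$ consists of the at most
  $k+1$ terms of $A_0$, together with terms of signs
  $e_0,\ldots,e_{T-1}$. Since $y_{T-1}>\rho$, $y_0\leq1$ and
  $\Phi_0=2^{-1/\theta}$, we get from \eqref{eq:step} that
  \[
  W(A)\geq p^{k+2}\Phi_{T-1}\geq p^{k+2}2^{-1/\theta}\rho^{\kappa_0}.
  \]
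  So part 2 holds with $c=p^{k+2}2^{-1/\theta}$.
\end{proof}

\subsection{Biased Coins}

\begin{proof}[Proof of Theorem~\ref{thm1}]
  Fix $\kappa\in(\kappa_0,1)$. Let $p<1/2$, $M$ and $n$ be given, and
  let $c$, $U$, $k$ and $\mathcal Q$ be as in
  Proposition~\ref{prop:main}. Let
  $J\subset(\beta_p-r^\kappa,\beta_p)$ be an open interval of length
  $r$, and let $1/\lambda$ be its midpoint. For small $r$, the
  interval $I=[\lambda-r/8,\lambda+r/8]$ lies in $U$. Since
  $U\subset(1/2,1)$, the inverse of every point of $I$ lies in $J$.

  For an integer $s\geq0$, call $B\in\mathcal Q$ \emph{$s$-good} if
  \[
  |B(\lambda)|<\frac r{16},\qquad W(B)>p^{-s}r^\kappa,\qquad
  \int\log^+|B|>\log M.
  \]
  By part 1 of Proposition~\ref{prop:main}, such a polynomial has
  exactly one root in $U$. This root is simple and lies in $I$. Denote
  its inverse by $\beta(B)\in J$. We have
  \[
  h(p)-\log\beta(B)=\log\frac{\beta_p}{\beta(B)}
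  \leq\beta_p-\beta(B)<r^\kappa<W(B).
  \]
  Corollary~\ref{cor:weight} gives $H(\beta(B),p)<\log\beta(B)$. By
  \eqref{eq:dim}, the number $\beta(B)$ is exceptional for $p$.

  We next show that an $n$-good polynomial exists when $r$ is small.
  Fix an integer $j$ with $\frac1{32}\log(j/2)>\log M$. Let $A$ be
  given by Proposition~\ref{prop:main} with $\rho=r/32$, and put
  \[
  L(z)=\sum_{i=1}^jz^{2^i\ell},
  \]
  where $\ell>\max\{k,\deg A\}$ is so large that $L(\lambda)<r/32$.
  Both $A+L$ and $A-L$ belong to $\mathcal Q$ and have modulus less
  than $r/16$ at $\lambda$. Their weights are at least
  $cp^j(r/32)^{\kappa_0}$. This exceeds $p^{-n}r^\kappa$ once $r$ is
  small in terms of $p$, $M$ and $n$.

  A sum of two powers of $2$ determines its summands, so
  $\int|L|^2=j$ and $\int|L|^4=2j^2-j$. By the Paley--Zygmund
  inequality, $|L|^2\geq j/2$ on a set of measure at least $1/8$.
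  Since $\max\{|A+L|,|A-L|\}\geq|L|$ everywhere,
  \[
  \int\log^+|A+L|+\int\log^+|A-L|\geq\frac1{16}\log\frac j2>2\log M.
  \]
  So one of $A\pm L$ is $n$-good.

  Finally, let $B$ be $s$-good with $s\geq1$, and apply
  Lemma~\ref{lem:gap} to the pair $(B,1)$. For all large $\ell$,
  \[
  \int\log^+|B+z^\ell|\geq\int\log|B+z^\ell|>\log M.
  \]
  Also $W(B+z^\ell)\geq pW(B)$ and $\lambda^\ell\to0$. Hence
  $B+z^\ell$ is $(s-1)$-good for all large $\ell$. By the same lemma,
  the numbers $\beta(B+z^\ell)$ are hyperbolic algebraic integers of
  Mahler measure greater than $M$, and so they belong to
  $E(p,M)\cap J$. They converge to $\beta(B)$ and are different from
  it. Induction on $s$ now shows that $\beta(B)$ lies in the $s$th
  derived set of $E(p,M)$. Taking $s=n$ completes the proof.
\end{proof}

The proof produces infinite families along which the dimension stays
bounded away from one. Such families can be very simple.

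\begin{example}
  Let $A(z)=1-z-z^2-z^3$, and let $\tau=1.83928\ldots$ be the
  tribonacci number, so that $A(1/\tau)=0$. By Lemma~\ref{lem:gap},
  for large $k$ the polynomial
  \[
  x^k-x^{k-1}-x^{k-2}-x^{k-3}+1
  \]
  has a hyperbolic root $\tau_k$, with $\tau_k\to\tau$. We have
  $|A(e^{it})|^2=4+8\cos t-8\cos^3t$, which equals $0.928$ when
  $\cos t=-0.6$. Therefore
  \[
  \lim_{k\to\infty}\log M(\tau_k)=\int\log^+|A|>\int\log|A|=\log\tau,
  \]
  and $\tau_k$ is not Pisot for large $k$.

  The two patterns exchanged by the relation $A+z^k$ have
  probabilities $p^3q^2$ and $p^2q^3$. The first inequality of
  Lemma~\ref{lem:loss} gives
  \[
  H(\tau_k,p)\leq(1-p^2q^2)h(p).
  \]
  For $p=1/3$ the right hand side is $0.60508\ldots$, while
  $\log\tau=0.60937\ldots$ and $h(p)=0.63651\ldots$. So for all large
  $k$, the measure $\nu_{\tau_k,1/3}$ has similarity dimension greater
  than $1.04$ and Hausdorff dimension less than $0.993$.
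\end{example}

\subsection{Uniform Digits}

For uniform digits the critical parameter $\beta=m$ is also the point
at which the overlaps disappear. The entropy loss and the distance to
the critical parameter are then of the same order, and we have to
compare constants.

\begin{proof}[Proof of Theorem~\ref{thm2}]
  The number $\lambda_N=1/\beta_N$ is the unique positive root of
  \[
  P_N(z)=1-(m-1)(z+\cdots+z^N)-z^{N+3}.
  \]
  We have
  \begin{equation}\label{eq:PN}
    (1-z)P_N(z)=1-mz+z^{N+1}R(z),\qquad R(z)=m-1-z^2+z^3.
  \end{equation}
  For $z=e^{it}$ and $w=\cos t$, expanding gives
  \[
  |R(z)|^2-|1-mz|^2=4(m-1)\,w(2w+1)(w-1),
  \]
  which is positive for $-1/2<w<0$. Also
  $R(1/m)=(m-1)(1-m^{-3})>0$. So Lemma~\ref{lem:gap} applies to the
  pair $(1-mz,R)$. It shows that $\beta_N\to m$, that $\beta_N$ is
  hyperbolic for large $N$, and that
  \[
  \lim_{N\to\infty}\log M(\beta_N)>\int\log|1-mz|=\log m.
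  \]
  Thus $\beta_N$ is not Pisot for large $N$.

  By \eqref{eq:PN}, $m\lambda_N-1=\lambda_N^{N+1}R(\lambda_N)$. This
  is positive and exponentially small, so $\beta_N<m$ and
  $(m\lambda_N)^N\to1$. It follows that
  \begin{equation}\label{eq:deficit}
    \log m-\log\beta_N
    =(1+o(1))\Bigl(1-\frac1m\Bigr)\Bigl(1-\frac1{m^3}\Bigr)m^{-N}.
  \end{equation}

  We now bound the entropy loss. Let $\epsilon=(\epsilon_i)$ be an
  integer vector with $|\epsilon_i|<m$. For a random word $u$, the
  probability that $u-\epsilon$ is again a word over
  $\{0,\ldots,m-1\}$ is $\prod_i(1-|\epsilon_i|/m)$. Take $\epsilon$
  to be the coefficient vector of $P_N$, and form the pairs
  $\{u,u-\epsilon\}$. In each pair $u_1=0$ and $(u-\epsilon)_1=m-1$,
  so the pairs are disjoint. Lemma~\ref{lem:loss} gives
  \[
  \log m-H(\beta_N)\geq2\log2\,\Bigl(1-\frac1m\Bigr)^2m^{-N}.
  \]
  The ratio of this bound to \eqref{eq:deficit} tends to
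  \begin{equation}\label{eq:ratio}
    2\log2\cdot\frac{1-m^{-1}}{1-m^{-3}}.
  \end{equation}
  For $m\geq4$ the limit exceeds $\frac32\log2>1$. Hence
  $H(\beta_N)<\log\beta_N$ for large $N$, and \eqref{eq:dim} gives the
  result.

  For $m=3$ we also use the multiple
  \begin{align*}
    Q_N(z)&=\bigl(1-z^{N+2}(1-z)\bigr)P_N(z)\\
    &=1-2(z+\cdots+z^N)-z^{N+2}+2z^{N+3}-2z^{2N+3}+z^{2N+5}-z^{2N+6}.
  \end{align*}
  Consider words of length $2N+7$. In a pair $\{u,v\}$ coming from
  either polynomial, we have $u_1=0$ and $v_1=2$. Pairs from $P_N$
  have $u_{N+3}\in\{0,1\}$ and $v_{N+3}\in\{1,2\}$, whereas pairs from
  $Q_N$ have $u_{N+3}=2$ and $v_{N+3}=0$. So all of the pairs are
  disjoint, and
  \[
  \log3-H(\beta_N)\geq
  2\log2\cdot\frac23\Bigl(\frac23+\frac8{243}\Bigr)3^{-N}.
  \]
  The ratio of this bound to \eqref{eq:deficit} tends to
  \[
  2\log2\cdot\frac{170}{243}\cdot\frac{27}{26}=\frac{170}{117}\log2.
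  \]
  This exceeds one, since $\log2>0.69>117/170$, and we conclude as
  before.
\end{proof}

\section{Further Comments and Questions}\label{sec:comments}

\begin{enumerate}
\item Neither argument covers the fair coin. The constant $\kappa$ in
  Theorem~\ref{thm1} does not deteriorate as $p\to1/2$, but the
  initial polynomial $A_0$ becomes longer and longer, and it does not
  exist when $\beta_p=2$. For $m=2$, the ratio \eqref{eq:ratio} is
  about $0.79$. The analogue of $Q_N$ raises it only to about $0.84$,
  and we need it to exceed $1$. Are there infinitely many non-Pisot
  $\beta\in(1,2)$ with $\dimH\nu_{\beta,1/2}<1$? It is possible that
  there are not, in which case $p=1/2$ would be the only bias with
  finitely many non-Pisot exceptions.
\item The positive box dimension in Corollary~\ref{cor1} comes from
  parameters accumulating at $\beta_p$. Do the exceptional parameters
  in a compact subinterval of $(1,\beta_p)$ have box dimension zero?
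\item The numbers in our theorems are hyperbolic, so their Garsia
  entropy is the Lyapunov exponent of the finite matrices of
  \cite{AFKP}. Our results say nothing about the other case discussed
  there, that of Salem numbers. For $p=1/2$ and degree at least six,
  we do not know whether the dimension is one.
\end{enumerate}

\end{document}
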